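# The weak-noise phase of KPZ growth in dimension $d\ge3$ without the Cole–Hopf transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lattice growth with a general smooth monotone rule, not assumed convex or symmetric, in dimension $d\ge 3$. For weak noise we prove that height fluctuations are bounded uniformly in time, that flat solutions converge to a stationary solution, that the associated generalized polymer is diffusive, and that large-scale fluctuations are Edwards–Wilkinson. We use neither a linearizing transform nor an explicit invariant measure.

## 1. The problem and the result

Let $A=\{0,\pm e_1,\dots,\pm e_d\}$ and consider
$$h_t(x)=\phi\big((h_{t-1}(x+a))_{a\in A}\big)+\beta z_{t,x},\qquad t\in\mathbb Z,\ x\in\mathbb Z^d. \tag{1}$$
The $z_{t,x}$ are i.i.d., either standard Gaussian or non-constant with values in $[-1,1]$. We assume that $\phi\in C^2(\mathbb R^A)$ and that, for some $\lambda,\kappa>0$:

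- **(H1)** $\nabla\phi(u)$ is a probability vector for every $u$. Equivalently, $\phi$ is monotone and commutes with adding constants.
- **(H2)** $|\phi''(u)[g,g]|\le\lambda\operatorname{Var}_{\nabla\phi(u)}(g)$ for all $u,g\in\mathbb R^A$.
- **(H3)** $\partial_a\phi(0)\ge\kappa$ for all $a\in A$.

Given (H1), the other two conditions hold whenever $\phi''$ is bounded and $\partial_a\phi\ge\kappa$ everywhere. Call this the *uniformly elliptic* case. It includes the discretized equation
$$h_t-h_{t-1}=\tfrac1{4d}\Delta h_{t-1}+F(\nabla h_{t-1})+\beta z_t,$$
with centred gradient, for any $F\in C^2$ with $|\partial_iF|\le 1/(4d)$ and bounded Hessian. The matrix $F''(0)$ is arbitrary, so anisotropic KPZ growth is included. The directed polymer rule $\phi(u)=\log\sum_a e^{u_a}$ also satisfies (H1)–(H3).

Write $S_{s,t}f$ for the solution at time $t$ started from $f$ at time $s$, and put $h^s_t=S_{s,t}0$. For $s\le r\le t$, let
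$$G^s_{t,r}(x,y)=\frac{\partial S_{r,t}f(x)}{\partial f(y)}\Big|_{f=h^s_r}.$$
This is the transition kernel of the backward walk $W$ that jumps from $(t,x)$ to $(t-1,x+a)$ with probability $\partial_a\phi(h^s_{t-1}(x+\cdot))$; see [3]. It is the lattice version of the generalized directed polymer of Bakhtin and Khanin [1].

### Previous results

The theory of Kardar, Parisi and Zhang [14] predicts that for $d\ge3$ and weak noise, generic growth behaves at large scales like the linear Edwards–Wilkinson equation.

For the isotropic quadratic nonlinearity and the polymer rule, the Cole–Hopf transform linearizes the dynamics, and much is known. Diffusivity goes back to [11]. Stationary solutions and their attraction are treated in [15]. Edwards–Wilkinson limits were proved at small coupling in [18, 10], and throughout the $L^2$ region in [9, 17]. For a stochastic Burgers equation, Gaussian fluctuations were proved in [7] using its explicit Gaussian invariant measure.

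For general rules, the best results I know are Chatterjee's. He proved $\operatorname{Var}h^0_t(x)=O(t)$, improved to $O(t/\log t)$ in several models [3]. Under a domination condition, he proved tightness of the gradient field and existence of a stationary gradient law [4]. He left open whether the gradient field converges in law.

For general convex Hamiltonians, Bakhtin and Khanin [1] conjectured a one force–one solution principle. They also conjectured that the generalized polymer is diffusive for weak forcing in $d\ge3$.

### The new result

Put $\gamma_*=(d-2)/4$.

**Theorem.** *Let $d\ge3$ and $\zeta>0$. There is $\beta_0=\beta_0(d,\kappa,\lambda,\zeta)>0$ such that, for $0<\beta\le\beta_0$, there exist $v\in\mathbb R$, $b\in\mathbb R^d$, a positive definite matrix $\Sigma$ and $\nu>0$ with the following properties.*

**(a) Bounded fluctuations.** *For all $t,r\ge0$ and all $x$,*
$$\mathbb P(|h^0_t(x)-vt|>r)\le2e^{-r/\zeta}.$$

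**(b) Stationary solution.** *The limit $H_t(x)=\lim_{s\to-\infty}(h^s_t(x)+vs)$ exists almost surely and solves (1). The field $H_t(x)-vt$ is space-time stationary, and*
$$\|h^{-n}_0(0)-vn-H_0(0)\|_2\le Cn^{-\gamma_*+\zeta}.$$
*Almost surely, every solution on $\mathbb Z\times\mathbb Z^d$ at bounded distance from $H$ equals $H$ plus a constant. Almost surely, for every uniformly bounded sequence $(f_n)$ and every $x$,*
$$S_{-n,0}f_n(x)-S_{-n,0}f_n(0)\to H_0(x)-H_0(0).$$

**(c) Diffusivity.** *Almost surely, the law of $(y-bN)/\sqrt N$ under $G^{-N}_{0,-N}(0,dy)$ converges to $\mathcal N(0,\Sigma)$.*

**(d) Edwards–Wilkinson limit.** *For $g\in C_c^\infty(\mathbb R^d)$, put $g_N(x)=N^{-d/2}g(x/\sqrt N)$. Let $\mathcal P_t$ be convolution with $\mathcal N(0,t\Sigma)$, and let $I_T(g)=\int_0^T\|\mathcal P_tg\|_{L^2}^2dt$. Then*
$$N^{\gamma_*}\sum_xg_N(x)\big(h^0_N(x)-\mathbb Eh^0_N(x)\big)\Rightarrow\mathcal N(0,\nu^2I_1(g)).$$
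*With $H_0$ in place of $h^0_N$, the limit is $\mathcal N(0,\nu^2I_\infty(g))$. Thus $H_0$ rescales to a Gaussian free field.*

In the uniformly elliptic case, the theorem holds for every initial slope $\theta$ with the same $\beta_0$: apply it to $u\mapsto\phi((u_a+\theta\cdot a)_a)$.

For this class of rules at weak noise, (b) answers Chatterjee's question and (c) proves the lattice form of the diffusivity conjecture. We do not treat the continuum equation. Uniqueness in (b) concerns bounded perturbations, not the full sublinear class of [1].

### Method

The starting point is the idea of Joseph, Khoshnevisan, Kim and Mueller [12]. They reverse time, so that solutions of different ages share their most recent noise, and prove by a weak-noise contraction that these solutions form a Cauchy family.

Their contraction comes from the Itô isometry, which does not control a gradient nonlinearity. We obtain a contraction between successive scales instead, in the spirit of [2, 19]. Rare large fluctuations are controlled by a John–Nirenberg argument in the reversed filtration. A related stopping argument for polymers appears in [13].

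## 2. Three tools

We write $\|\cdot\|_p$ for $L^p(\mathbb P)$ norms, $|\cdot|_q$ for sequence norms, and $|\cdot|$ for the maximum norm on $\mathbb R^d$.

The first lemma is a discrete form of the exponential change of variables for equations with quadratic gradient growth; see [16].

**Lemma 1.** *Let $\Psi(f)=S_{s,t}f(x)$. Then $\Psi'(f)$ is a probability vector, and*
$$|\Psi(f+g)-\Psi(f)|\le|g|_\infty,\qquad |\Psi'(f+g)-\Psi'(f)|_1\le\lambda|g|_\infty, \tag{2}$$
$$e^{\pm\lambda(\Psi(f+g)-\Psi(f))}\le\Psi'(f)[e^{\pm\lambda g}], \tag{3}$$
$$|\Psi(f+g)-\Psi(f)|\le\Psi'(f)\big[|g|e^{\lambda|g|}\big]. \tag{4}$$
*Only the values of $g$ within distance $t-s$ of $x$ matter.*

*Proof.* Property (H1) is preserved by composition. So is (H2), with the same $\lambda$, by the law of total variance and the chain rule
$$(\Psi\circ\Phi)''[g,g]=\Psi''[\Phi'g,\Phi'g]+\Psi'\big[\Phi''[g,g]\big].$$
Polarization gives $|\Psi''[g,k]|\le\lambda|g|_\infty|k|_\infty$, and (2) follows.

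For $\sigma=\pm\lambda$, the function $F(y)=\exp(\sigma\Psi(\sigma^{-1}\log y))$ is homogeneous of degree one on the positive orthant. Its second derivative in the direction $(y_xk_x)_x$ is
$$F(y)\big(\sigma^{-1}\Psi''[k,k]-\operatorname{Var}_{\Psi'}(k)\big)\le0.$$
Hence $F(y')\le\nabla F(y)\cdot y'$, which is (3). Finally, (4) follows from (3) and $u\le e^u-1\le ue^u$ for $u\ge0$. ∎

**Lemma 2.** *There is $\delta_0(\lambda)\in(0,1)$ with the following property. Suppose $\beta\le\delta\le\delta_0$. Let $(f_t)$ be deterministic functions, indexed by an interval of times, such that*
$$\mathbb E|S_{s,t}f_s(x)-f_t(x)|\le\delta^2\quad\text{for all }s\le t\text{ and }x.$$
*Then, for all $s\le t$, $x$ and $u\ge0$,*
$$\mathbb P(|S_{s,t}f_s(x)-f_t(x)|>u)\le2e^{-u/(20\delta)}.$$

*Proof.* Induct on $R=t-s$, the case $R=0$ being trivial. Let $\mathcal F_r$ be generated by the noise at times in $(t-r,t]$, and put
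$$Y_r=S_{t-r,t}f_{t-r}(x),\qquad M_r=\mathbb E[Y_R\mid\mathcal F_r].$$
For $r\ge1$, the field $g=S_{s,t-r}f_s-f_{t-r}$ is independent of $\mathcal F_r$. By induction, $\mathbb E[|g(y)|e^{2\lambda|g(y)|}]\le1$ if $\delta_0$ is small. Thus (4) and Cauchy–Schwarz give
$$\mathbb E\big[|Y_R-Y_r|\,\big|\,\mathcal F_r\big]\le\delta,\qquad r\ge1. \tag{5}$$
By (2), $Y_r$ is $\beta$-Lipschitz, in the maximum norm, in the $r$-th layer of noise.

For bounded noise, $M_r$ therefore lies in an $\mathcal F_{r-1}$-measurable interval of length $4\delta$. So $M$ has jumps at most $4\delta$, and $\mathbb E[|Y_R-M_r|\mid\mathcal F_r]\le2\delta$ for all $r\ge0$.

For Gaussian noise, reveal each layer through Brownian motions. Then $M$ extends to a continuous martingale. For $\rho\in[r-1,r]$, the Gaussian Poincaré inequality gives $\operatorname{Var}(Y_r\mid\mathcal F_\rho)\le\beta^2$. With (5), this yields $\mathbb E[|Y_R-M_\rho|\mid\mathcal F_\rho]\le4\delta$.

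In both cases, Doob's inequality shows that after any stopping time, $M$ moves by $8\delta$ with conditional probability at most $1/2$. Each such move has size at most $12\delta$. Since $|M_0-f_t(x)|\le\delta^2$, we get $\mathbb P(|Y_R-f_t(x)|>12\delta j)\le2^{-j}$ for all integers $j\ge0$. This implies the claim. ∎

**Random walk estimates.** Let $\pi_0=\nabla\phi(0)$, with mean $b_0$ and covariance $\Sigma_0$. For $(b,\Sigma)$ near $(b_0,\Sigma_0)$, put $\Gamma=\Sigma+bb^{\mathsf T}$. Define $\pi_{b,\Sigma}$ by giving

- mass $|\Gamma_{ij}|/2$ to each of $\pm(e_i+\operatorname{sgn}(\Gamma_{ij})e_j)$, for $i<j$;
- mass $(\Gamma_{ii}-\sum_{j\ne i}|\Gamma_{ij}|\pm b_i)/2$ to $\pm e_i$;
- the remaining mass to $0$.

This law has mean $b$ and covariance $\Sigma$. It is Lipschitz in these parameters and equals $\pi_0$ at $(b_0,\Sigma_0)$. On a neighbourhood whose size depends only on $d,\kappa$, it gives mass at least $\kappa/2$ to each point of $A$.

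For such laws $\pi,\pi'$, with means $b,b'$, and for forward differences $\nabla^\alpha$ of order $|\alpha|\le3$,
$$|\nabla^\alpha\pi^{*m}|_\infty\le Cm^{-(d+|\alpha|)/2},\qquad|\nabla^\alpha\pi^{*m}|_1\le Cm^{-|\alpha|/2}, \tag{6}$$
$$|\pi^{*m}-\pi'^{*m}|_1\le C\big(\sqrt m\,|b-b'|+|\pi-\pi'|_1\big). \tag{7}$$
Indeed, up to exponentially small mass, $\pi^{*m}$ is a mixture of translated products of symmetric binomial laws with at least $m/C$ trials each. This gives (6).

For (7), telescope the difference of powers. Write $\pi-\pi'$ as first differences with coefficients $O(|b-b'|)$ plus second differences with coefficients $O(|\pi-\pi'|_1)$. Then apply (6) to the longer convolution factor in each term.

## 3. Induction on scales

Choose $\eta>0$ small in terms of $d,\zeta$, and set
$$\varepsilon=\eta^3,\qquad\gamma=\gamma_*-\eta,\qquad p=\lceil(2d+3)/\varepsilon\rceil,\qquad K=100d^2p,$$
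$$\delta=\min\{\delta_0,\ \zeta/20,\ \varepsilon/(40\lambda K)\}.$$
Next choose an integer $\tau_0$ large, and finally $\beta_0\le\delta$ small. Define $\tau_{k+1}=\lceil\tau_k^\eta\rceil\tau_k$.

The letter $c$ denotes constants depending only on $d$. Constants $C$ may depend on $d,\kappa,\lambda,\zeta,\eta$, but in this section not on $\tau_0$ or $k$. At scale $\tau$, the notation $U\lesssim V$ means $U\le\tau^{c\varepsilon}V$. It absorbs constants $C$ because $\tau_0$ is large.

A term $O(\tau^{-10d^2})$ is called *negligible*. In this section such terms are multiplied by at most $\tau^{2d}$, and we usually omit them. Taking a maximum of at most $\tau^{2d+3}$ random variables costs a factor at most $\tau^\varepsilon$ in $L^p$.

Write $h(m)=h^{-m}_0(0)$, and identify a law on $\mathbb Z^d$ with its random walk kernel.

**Proposition 3.** *There are laws $\pi_k=\pi_{b_k,\Sigma_k}$ satisfying*
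$$|b_{k+1}-b_k|\le\tau_k^{-3/5},\qquad|\Sigma_{k+1}-\Sigma_k|\le\tau_k^{-1/10}, \tag{8}$$
*such that the following hold for every $k$, with $\tau=\tau_k$.*

- **(A$_k$)** *For $\tau\le m\le2\tau$,* $\ \|h(m)-h(\tau)-\mathbb E[h(m)-h(\tau)]\|_p\le\tau^{-\gamma}$.
- **(B$_k$)** $\big\|\,|(G^0_{3\tau,\tau}-\pi_k^{*\tau}G^0_{2\tau,\tau})(0,\cdot)|_1\big\|_p\le\tau^{-1/8}$.
- **(C$_k$)** *For $0\le t\le10\tau$,* $\ \mathbb E\,G^0_{t,0}(0,\{y:|y-b_kt|>\tau^{1/2+\varepsilon}\})\le\tau^{-1/10}$.

At $\beta=0$, the left sides of (A$_0$) and (B$_0$) vanish, and (C$_0$) holds strictly by Hoeffding's inequality. By (2), all three hold for small $\beta$, uniformly in $\phi$. Also, (8) keeps all $\pi_k$ in the neighbourhood where (6) and (7) hold.

Assume the assertions through level $k$. Put $\tau=\tau_k$, $n=\tau_{k+1}$ and $\ell=n/\tau$.

### Step 1. The velocity

For $0\le r\le\tau$, let $\chi(r)=\mathbb E[h(\tau+r)-h(\tau)]$, and put $v_k=\chi(\tau)/\tau$. For $\tau\le m\le2\tau^2$, compare the solutions started at $-m-r$ and $-m$ at time $-m+\tau$. Then (A$_k$) and (2) give
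$$\|h(m+r)-h(m)-\chi(r)\|_p\le\tau^{\varepsilon-\gamma}.$$
Telescope $\mathbb E[h(\tau+r\tau)-h(\tau)]$ in steps of length $r$, and again in steps of length $\tau$. Comparing the results gives $|\chi(r)-rv_k|\le2\tau^{\varepsilon-\gamma}$. Therefore
$$\|h(m+r)-h(m)-rv_k\|_p\le3\tau^{\varepsilon-\gamma}. \tag{9}$$
With $\rho_k=\tau_k^{-\gamma_*+3\eta}$, summation yields
$$\|h(m)-h(\tau)-(m-\tau)v_k\|_p\le\rho_k\quad(\tau\le m\le2n),\qquad n|v_{k+1}-v_k|\le2\rho_k. \tag{10}$$

The same bounds hold at earlier levels. Thus $\max_{m\le\tau_{j+1}}\|h(m)-mv_j\|_p$ increases by at most $2\rho_{j-1}+\rho_j$ from level $j-1$ to level $j$. At level $0$ it is at most $\rho_0+o(1)$ as $\beta\to0$. By the choice of $\tau_0$ and $\beta_0$,
$$\max_{m\le n}\|h(m)-mv_k\|_p\le\delta^2/2. \tag{11}$$

For the rest of this section, replace $\phi$ by $\phi-v_k$. This changes neither the kernels nor the centred heights.

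### Step 2. Confinement of the walk

Put
$$M=\frac\varepsilon\lambda\log\tau,\qquad D=\tau^{1/2+10\varepsilon},\qquad\mathcal C=\{(t,x):0\le t\le\tau^2,\ |x|\le2\tau^2-t\}.$$
Backward walks started in $\mathcal C$ remain there until time $0$. Call the noise *tame* if, for all $(t,x)\in\mathcal C$ and $\max(0,t-10\tau)\le s\le t$:

- $|h^s_t(x)|\le M$;
- the walk of $h^s$ from $(t,x)$ satisfies $\max_{s\le r\le t}|W_r-x-b_k(t-r)|\le D$ with probability at least $1-\tau^{-K}$.

**Lemma 4.** *The noise is tame with probability at least $1-\tau^{-K}$.*

*Proof.* By (11) and Lemma 2 with $f\equiv0$, we have $\mathbb P(|h^s_t(x)|>M)\le2\tau^{-2K}$.

Fix $s,t,x$ and define
$$f_r(y)=\min\{3M,\ \tau^{-1/2-5\varepsilon}|y-x-b_k(t-r)|\},\qquad s\le r\le t.$$
For $r\le r'$, apply (4) at base point $0$ with $g=f_r-f_{r'}(y)$. By (11) and (C$_k$),
$$\mathbb E|S_{r,r'}f_r(y)-f_{r'}(y)|\le\delta^2/2+\tau^{3\varepsilon}(\tau^{-4\varepsilon}+3M\tau^{-1/10})\le\delta^2.$$
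Lemma 2 gives $\mathbb P(S_{s,t}f_s(x)>M)\le2\tau^{-2K}$.

By a union bound, with probability at least $1-\tau^{-K}$ we have $|h^s_t(x)|\le M$ and $S_{s,t}f_s(x)\le M$ for all the triples $(s,t,x)$. Work on this event. Inequality (3), with the minus sign, gives $G^s_{t,s}e^{-\lambda f_s}(x)\ge\tau^{-2\varepsilon}$. With $R=\tau^{1/2+6\varepsilon}$ and $q=\tau^{-3\varepsilon}$, it follows that
$$G^s_{t,s}(x,\{y:|y-x-b_k(t-s)|\le R\})\ge\tau^{-2\varepsilon}-\tau^{-3\varepsilon}\ge q. \tag{12}$$

Let $p_j$ be the probability that $|W_r-x-b_k(t-r)|$ ever reaches $4jR$. This distance changes by at most $2$ per step. By the Markov property and (12), its final value lies in $[(4j-1)R,(4j+1)R+2]$ with probability at least $qp_j$.

These intervals are disjoint, so $q\sum_{i>j}p_i\le p_j$. Hence $T_j=\sum_{i\ge j}p_i$ satisfies $(1+q)T_{j+1}\le T_j$, and $T_1\le20\tau$. Taking $j=\lfloor\tau^{4\varepsilon}/4\rfloor$ gives $p_j\le\tau^{-K}$. ∎

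### Step 3. The new drift and covariance

Let $q_1=\mathbb EG^0_{2\tau,\tau}(0,\cdot)$ and $q_2=\mathbb EG^0_{3\tau,\tau}(0,\cdot)$. Define
$$\tau b_{k+1}=\operatorname{mean}(q_2)-\operatorname{mean}(q_1),\qquad\tau\Sigma_{k+1}=\operatorname{Cov}(q_2)-\operatorname{Cov}(q_1).$$
By (B$_k$), $|q_2-\pi_k^{*\tau}*q_1|_1\le\tau^{-1/8}$. Both laws are supported in $\{|y|\le2\tau\}$, and both put negligible mass farther than $2D$ from $2\tau b_k$. Therefore
$$|b_{k+1}-b_k|\lesssim\tau^{-5/8},\qquad|\Sigma_{k+1}-\Sigma_k|\lesssim\tau^{-1/8},$$
which proves (8). Put $P=\pi_{k+1}^{*\tau}$. By (7), $|P-\pi_k^{*\tau}|_1\lesssim\tau^{-1/8}$.

Use block notation $\mathsf h^i_j=h^{i\tau}_{j\tau}$ and $\mathsf G^i_{j,j'}=G^{i\tau}_{j\tau,j'\tau}$, on a time interval $[0,L\tau]$ with $L\le\tau$. Define
$$u^i_j=\mathsf h^{i-1}_j-\mathsf h^i_j,\qquad E_i=\mathsf G^i_{i+3,i+1}-P\mathsf G^i_{i+2,i+1},$$
$$Z_i=\sup_x|u^i_{i+1}(x)|,\qquad X_i=\sup_x|E_i(x,\cdot)|_1\le2.$$
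These suprema, and the error bounds below, are over the relevant time slice of $\mathcal C$. Errors in kernels are measured by the $\ell^1$ norms of rows.

In block units, $Z_i$ depends on the noise in $(i-1,i+1]$, and $X_i$ on the noise in $(i,i+3]$. Put $Z=\max Z_i$ and $X=\max X_i$. By (9) and (B$_k$),
$$\|Z\|_p\lesssim\tau^{-\gamma},\qquad\|X\|_p\lesssim\tau^{-1/8}. \tag{13}$$

With $x_*=\lfloor2\tau b_{k+1}\rfloor$ and multi-index binomial coefficients, define
$$\mu_i^\alpha(x)=\sum_yE_i(x,y)\binom{y-x-x_*}{\alpha},\qquad1\le|\alpha|\le2.$$
By construction, $q_2$ and $P*q_1$ have the same moments through order two. Together with Lemma 4, this gives
$$\mathbb E\mu_i^\alpha(x)=0,\qquad\|\mu_i^\alpha(x)\|_p\lesssim\tau^{|\alpha|/2-1/8}. \tag{14}$$

### Step 4. Spatial decorrelation

A *$\tau$-field at time $t$* means either $\mu_i^\alpha(x)$ with $t=(i+3)\tau$, or a fixed $C$-Lipschitz function of at most three heights $h^s_t(x)$ with $t-10\tau\le s\le t$. For such a field $Y$, let $Y^\circ(x)$ be the conditional expectation of $Y(x)$ given the noise in the tube
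$$\{(r,y):t-10\tau<r\le t,\ |y-x-b_k(t-r)|\le4D\}.$$

**Lemma 5.** *The norm $\|Y(x)-Y^\circ(x)\|_p$ is negligible. If $Y_i$ are $\tau$-fields at distinct multiples of $\tau$, with $\|Y_i(x)\|_p\le B$, then for deterministic weights $\psi_i$,*
$$\Big\|\sum_{i,x}\psi_i(x)(Y_i(x)-\mathbb EY_i(x))\Big\|_p\lesssim\tau^{d/4}B\Big(\sum_i|\psi_i|_2^2\Big)^{1/2}+\tau^{-10d^2}\sum_i|\psi_i|_1.$$

*Proof.* By stationarity take $(t,x)=(10\tau,0)$. Resample the noise outside the tube, and suppose both configurations are tame.

Let $w$ be the difference of the two solutions started flat at a time $s\in[0,t]$. By (3), $e^{\lambda|w|}$ is a submartingale along the first solution's walk until the walk leaves the tube. Moreover, $w_s=0$ and $|w|\le2M$. Hence, within distance $3D$ of the tube's axis,
$$e^{\lambda|w|}\le1+\tau^{2\varepsilon-K}.$$
By (2), the two walks' transition probabilities differ by at most $\tau^{1-K}$ within distance $2D$ of the axis. Walks started within distance $D$ of the axis can therefore be coupled with failure probability at most $\tau^{3-K}$. Since $P$ has negligible mass farther than $D$ from $\tau b_k$, the two values of $Y(x)$ differ negligibly.

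Without tameness, their difference has $L^{2p}$ norm at most $\tau^3$. Lemma 4 and Cauchy–Schwarz make this contribution negligible too. Jensen's inequality proves the first assertion.

For the second, replace $Y_i$ by $Y_i^\circ$ and partition space into cubes of side $\lceil8D\rceil+1$. Split the pairs (time, cube) into boundedly many classes within which the tubes of different pairs are disjoint. In each class the contributions are independent. A cube $Q$ contributes $L^p$ norm at most $CBD^{d/2}|\psi_i1_Q|_2$. The Marcinkiewicz–Zygmund inequality finishes the proof. ∎

### Step 5. Linearization, and proof of (C$_{k+1}$)

By (2), $|u^i_j|\le Z_i$ for $j\ge i+1$. Applying (2) to the kernels gives, for $i'\le i$,
$$\mathsf G^{i'}_{i+3,i+1}-P\mathsf G^{i'}_{i+2,i+1}=E_i+O\Big(\sum_{j>i'}Z_j\Big). \tag{15}$$
Telescoping yields, for $J\ge i+2$,
$$\mathsf G^{i'}_{J,i+1}=P^{J-i-2}\mathsf G^{i'}_{i+2,i+1}+O\Big(\sum_{j\ge i}X_j+L\sum_{j>i'}Z_j\Big). \tag{16}$$
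Also by (2), $u^i_J=\mathsf G^i_{J,i+2}u^i_{i+2}+O(Z_i^2)$. Use this at $J$ and at $i+3$, and apply (16) with $(i,i+1)$ in place of $(i',i)$. For $J\ge i+3$ we obtain
$$u^i_J=P^{J-i-3}u^i_{i+3}+O\Big(Z_i\sum_{j>i}X_j+L^2Z^2\Big). \tag{17}$$

**Lemma 6.** *For tame noise and $0\le r\le t\le L\tau$, the law $G^0_{t,r}(0,\cdot)$ can be coupled with $\pi_{k+1}^{*(t-r)}$ so that the samples are within distance $3D$, except with probability $O(LX+L^2Z)$ plus a negligible term.*

*Proof.* First consider a short kernel $G^0_{t',r'}$, meaning $t'-r'\le3\tau$. By (2), changing its superscript to $(\lfloor r'/\tau\rfloor-1)_+\tau$ costs $O(LZ)$. Tameness then puts its displacement within $D$ of $b_k(t'-r')$.

Let $i=\lceil r/\tau\rceil$ and $J=\lfloor t/\tau\rfloor$. If $J<i+2$, the kernel is short. Otherwise (16) gives
$$G^0_{t,r}=G^0_{t,J\tau}P^{J-i-2}G^0_{(i+2)\tau,r}+O(LX+L^2Z).$$
Replace the short pieces by independent $\pi_{k+1}$-walks of the same durations. By Hoeffding's inequality, their total deviation from drift $b_k$ exceeds $D$ with negligible probability. ∎

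Take $L=10\ell$. Since $3D\le n^{1/2+\varepsilon}/2$, Lemma 6, (13) and Hoeffding's inequality bound the left side of (C$_{k+1}$) by $\ell^2\tau^{c\varepsilon-1/8}\le n^{-1/10}$.

### Step 6. Proof of (B$_{k+1}$)

Take $L=3\ell$. For $|f|_\infty\le1$, put $w_j=\mathsf G^0_{j,\ell}f$. We must bound
$$\Delta=(w_{3\ell}-P^\ell w_{2\ell})(0)$$
uniformly in $f$. Since $|\Delta|\le2$, we may assume tameness.

Let $\Theta=\sum_{|i-j|\ge3}X_iX_j$. By independence, $\|\Theta\|_p\lesssim\ell^2\tau^{-1/4}$. If $\Theta\ge1$, use $|\Delta|\le2\Theta$. Assume now that $\Theta<1$. Since $(\sum X_i)(\sum X_i-10)\le\Theta$, we have $\sum X_i\le11$.

By (15), for $i\ge\ell-1$,
$$w_{i+3}=Pw_{i+2}+E_iw_{i+1}+O(\ell Z). \tag{18}$$
Put $s_\ell=w_\ell$ and $s_j=P^{j-\ell-1}w_{\ell+1}$ for $j>\ell$. The rows of $E_i$ sum to zero and, up to negligible mass, are supported in sets of diameter $CD$. Thus (6) gives
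$$|E_is_{i+1}|\lesssim X_i(i-\ell+2)^{-1/2}.$$
Subtract $s_{i+3}=Ps_{i+2}$ from (18) and apply the discrete Gronwall inequality:
$$\max_j|w_j-s_j|\lesssim\sum_{j\ge\ell-1}X_j(j-\ell+2)^{-1/2}+\ell^2Z.$$

Sum (18) over $2\ell-2\le i\le3\ell-3$ against $P^{3\ell-3-i}$, and insert this bound. Products $X_iX_j$ with $|i-j|\ge3$ contribute at most $\Theta$. The other products contribute $O(\ell^{-1/2}X)$. Hence
$$\Big|\Delta-\sum_iP^{3\ell-3-i}E_is_{i+1}(0)\Big|\lesssim\Theta+\ell^{-1/2}X+\ell^2Z.$$

For these $i$, third differences of $s_{i+1}$ are $O(n^{-3/2})$. The discrete Taylor formula gives
$$E_is_{i+1}(x)=\sum_{1\le|\alpha|\le2}\mu_i^\alpha(x)\nabla^\alpha s_{i+1}(x+x_*)+O(X_iD^3n^{-3/2}).$$
The remainders sum to $\lesssim\ell^{-1/2}X$. The main terms are bounded, uniformly in $f$, by $\sum_{\alpha,y}|T_\alpha(y)|$, where
$$T_\alpha(y)=\sum_{i,x}P^{3\ell-3-i}(0,x)\,\nabla_x^\alpha P^{i-\ell}(x+x_*,y)\,\mu_i^\alpha(x).$$

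By Hoeffding's inequality, the $y$ farther than $n^{1/2+\varepsilon}$ from $(2\ell-1)\tau b_{k+1}$ contribute negligibly. For the other $y$, use (6), (14) and Lemma 5, treating the single term $i=3\ell-3$ directly. This gives
$$\|T_\alpha(y)\|_p\lesssim n^{-(d+|\alpha|)/2}\tau^{|\alpha|/2-1/8}\Big(1+\sum_{j\ge1}j^{-d/2}\Big)^{1/2}.$$
There are $\lesssim n^{d/2}$ such $y$. Altogether,
$$\Big\|\sup_f|\Delta|\Big\|_p\lesssim\ell^{-1/2}\tau^{-1/8}+\ell^2\tau^{-1/4}+\ell^2\tau^{-\gamma}.$$
For small $\eta$, this implies (B$_{k+1}$).

### Step 7. Proof of (A$_{k+1}$)

Take $L=2\ell$ and $n<m\le2n$. Choose $i_0$ with $(i_0-1)\tau\le2n-m<i_0\tau$. Redefine $\mathsf h^{i_0-1}$ to start at time $2n-m$, and use only indices $i\ge i_0$. By (9), estimates (13) and (17) remain valid.

The difference $h(m)-h(n)$ has the law of
$$F=\sum_{i=i_0}^\ell u^i_{2\ell}(0).$$
Its linear approximation is $\Lambda=\sum_{i=i_0}^\ell P^{2\ell-i-3}u^i_{i+3}(0)$. By Lemma 5 and (6),
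$$\|\Lambda-\mathbb E\Lambda\|_p\lesssim\tau^{d/4-\gamma}(\ell n^{-d/2})^{1/2}=\ell^{-\gamma_*}\tau^{-\gamma}. \tag{19}$$
This is the contraction, and it requires $d\ge3$. It remains to control the nonlinear error without losing moments.

Set $\vartheta=\ell^{-4d}$. By (13), $|\mathbb E\Lambda|\le\vartheta$. For $i_0\le j\le\ell+1$, let
$$U_j=|\mathsf h^{j-2}_{j+1}-\mathsf h^j_{j+1}|+|\mathsf h^{j-1}_{j+1}-\mathsf h^j_{j+1}|\le3Z,$$
omitting the first term if $j=i_0$. Let $\mathcal B$ be the event that at least one of the following occurs:

1. $Z_i,Z_j>\vartheta$ for some $|i-j|\ge2$.
2. $Z_i,X_j>\vartheta$ for some $j>i$.
3. Some $U_j$ exceeds $\vartheta$ at two points of its slice of $\mathcal C$ more than $8D$ apart.

In the first two cases the two variables are independent. In the third they become independent after replacing $U_j$ by $U_j^\circ$. Markov's inequality, (13), Lemma 5 and a union bound give
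$$\mathbb P(\mathcal B)^{1/p}\lesssim\ell^2\vartheta^{-2}\tau^{-\gamma-1/8}. \tag{20}$$
For tame noise, $|F|\le2M\ell$. Non-tame noise contributes negligibly, since $\|F\|_{2p}\le\tau^3$. We now consider tame noise outside $\mathcal B$.

*Case 1: $Z\le\ell^{-2d}$.* By (17) and $\ell^3Z^2\le\ell^{-d/2}Z$,
$$|F-\Lambda|\le C\sum_{i<j}Z_iX_j+C\ell^{-d/2}Z.$$
By independence, the sum has $L^p$ norm $\lesssim\ell^2\tau^{-\gamma-1/8}$.

*Case 2: $Z>\ell^{-2d}$.* Let $j$ be the largest index with $Z_j>\vartheta$. The terms of $F$ with indices other than $j-1,j$ sum to at most $\ell\vartheta$ in absolute value. If $j>\ell+1$, there are no further terms. Otherwise, (4) and tameness bound the remaining terms by
$$2\tau^{2\varepsilon}\,\mathsf G^j_{2\ell,j+1}U_j(0).$$
All $Z_i$ and $X_i$ with $i>j$ are at most $\vartheta$. Thus (16) gives
$$\mathsf G^j_{2\ell,j+1}=P^{2\ell-j-3}\mathsf G^j_{j+3,j+1}+O(\ell^2\vartheta).$$
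The set $\{U_j>\vartheta\}$ has diameter at most $8D$. By tameness, the last kernel reaches it with non-negligible probability only from a cube of side $CD$. By (6), $P^{2\ell-j-3}$ gives that cube mass $\lesssim\ell^{-d/2}$. Consequently,
$$|F|+|\mathbb E\Lambda|\lesssim\ell\vartheta+Z(\ell^{-d/2}+\ell^2\vartheta)\lesssim\ell^{-d/2}Z.$$

Combining the two cases with (19) and (20),
$$\|F-\mathbb EF\|_p\le2\|F-\mathbb E\Lambda\|_p\lesssim\tau^{-\gamma}\big(\ell^{-\gamma_*}+\ell^{8d+3}\tau^{-1/8}\big).$$
For small $\eta$, the first term dominates. Since $\ell^{\gamma_*-\gamma}\ge\tau^{\eta^2}$ and $\varepsilon=\eta^3$, the resulting bound is at most $n^{-\gamma}$. This proves (A$_{k+1}$) and Proposition 3. ∎

## 4. Proof of (a), (b) and (c)

By (8) and (10), $(v_k,b_k,\Sigma_k)$ converges to a limit $(v,b,\Sigma)$, with $\Sigma$ positive definite.

**Part (a).** Letting $k\to\infty$ in (11) gives $\|h(m)-mv\|_p\le\delta^2/2$ for every $m$. Apply Lemma 2 with $f_t\equiv vt$.

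**Part (b).** By (10), $\tau_{k+1}|v-v_k|\le C\rho_k$. Summing (10) over levels shows that $h(m)-mv$ is Cauchy in $L^p$, and its limit satisfies
$$\|h(m)-mv-H_0(0)\|_p\le Cm^{-\gamma_*+c\eta}. \tag{21}$$
Since $p$ is large, Borel–Cantelli gives almost sure convergence. Translation gives convergence at every space-time point. Stationarity and equation (1) pass to the limit.

Let $G_{t,r}$ be the kernels obtained by linearizing at $H$. Replace $H$ by the solution started flat at $t-3\tau_k$, using (2) and (21). Then (B$_k$) and (6) show that, for fixed $t,x,x'$,
$$\mathbb E|G_{t,t-2\tau_k}(x,\cdot)-G_{t,t-2\tau_k}(x',\cdot)|_1\to0.$$
Total variation decreases under Markov kernels. Hence, almost surely, for all $t,x,x'$,
$$|G_{t,r}(x,\cdot)-G_{t,r}(x',\cdot)|_1\to0\quad\text{as }r\to-\infty. \tag{22}$$

Suppose $H+w$ solves (1) for all times, with $w$ bounded and $\sup w>\inf w$. By monotonicity, $\sup_xw_t$ is nonincreasing in $t$ and $\inf_xw_t$ is nondecreasing. So we can choose $t,x,x'$ with $w_t(x)$ and $w_t(x')$ arbitrarily close to $\sup w$ and $\inf w$, respectively.

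By (3), for every $r\le t$, the set $\{w_r>(\sup w+\inf w)/2\}$ then has mass at least $3/4$ under $G_{t,r}(x,\cdot)$ and at most $1/4$ under $G_{t,r}(x',\cdot)$. This contradicts (22), so $w$ is constant.

Finally, the fields $S_{-n,t}f_n-h^{-n}_t$ are uniformly bounded by (2). For every subsequential pointwise limit $w$, the field $H+w$ solves (1). Thus $w$ is constant, which proves the attraction statement.

**Part (c).** Put $\omega=1/(100d)$. Call level $k$ *admissible* for $N$ if
$$\tau_k^\omega\le N/\tau_k\le\tau_k^{3\omega}.$$
Since $\eta$ is much smaller than $\omega$, every large $N$ has an admissible level. At this level, $D=o(\sqrt N)$, and $N|b_{k+1}-b|=o(\sqrt N)$ by (8).

Apply Lemma 6 to the time interval $[-N,0]$. By Lemma 4 and (13), the coupling failure probability, as a function of the noise, has $L^p$ norm at most $\tau_k^{-1/20}$. It tends to zero almost surely by Borel–Cantelli. The central limit theorem for $\pi_{k+1}^{*N}$ proves (c). ∎

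## 5. Proof of (d)

Constants may now depend on $g$. Choose an admissible level for $N$, use the notation of Section 3 at that level, and put $Q=N/\tau$. For an integer $T\in[N,NQ^{1/4}]$, let
$$F_{N,T}=N^{\gamma_*}\sum_xg_N(x)\big(h^0_T(x)-\mathbb Eh^0_T(x)\big).$$
Set $L=\lceil T/\tau\rceil\le\tau^{4\omega}$. Shift time so that the solution ends at $L\tau$, treating the incomplete first block as in Step 7. Up to a constant, its final value is
$$\mathsf h^{L-3}_L+\sum_{i=1}^{L-3}u^i_L. \tag{23}$$

### The most recent blocks

We first show that $\mathsf h^{L-3}_L$ contributes little. Let $j_0$ be the first level with $\tau_{j_0}\ge N^{1/(4d)}$. For large $N$, we have $\tau_{j_0}\le N^{1/(2d)}$. Telescope this field over solutions of ages $\tau_{j_0},\dots,\tau_k,3\tau_k$, all ending at the same time.

The solution of age $\tau_{j_0}$ has bounded variance and dependence range $2\tau_{j_0}$. Its contribution to $F_{N,T}$ has $L^2$ norm at most
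$$CN^{\gamma_*-d/4}\tau_{j_0}^{d/2}\le CN^{-1/4}.$$
By (10), the increment ending at age $\tau_j$ is a $\tau_j$-field with centred $L^p$ norm at most $\tau_j^{-\gamma_*+c\eta}$. Lemma 5 at level $j$ bounds its contribution by
$$\tau_j^{c\eta}(\tau_j/N)^{1/2}+N^{-d}.$$
The last increment satisfies the same bound with $j=k$. The total is $O(\tau^{c\eta}Q^{-1/2})$.

### The remaining blocks

Put
$$Y_i=u^i_{i+3},\qquad\psi_i=g_NP^{L-i-3},\qquad V_i=N^{\gamma_*}\sum_x\psi_i(x)(Y_i(x)-\mathbb EY_i(x)).$$
By (13) and (17), replacing the sum in (23) by its linearization costs at most
$$\tau^{c\eta}Q^{\gamma_*}L^3\tau^{-1/8}\le\tau^{-1/20}$$
in $L^2$, after normalization. Lemma 5 gives $\|V_i\|_p\le\tau^{c\eta}Q^{-1/2}$. Dropping the incomplete block, we obtain
$$\Big\|F_{N,T}-\sum_{i=2}^{L-3}V_i\Big\|_2\le\tau^{c\eta}Q^{-1/2},\qquad\sum_i\mathbb E|V_i|^3\le\tau^{c\eta}Q^{-1/4}. \tag{24}$$
Both bounds tend to zero. The variable $V_i$ depends only on the noise in blocks $(i-1,i+3]$, so the sequence $(V_i)$ is $3$-dependent.

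### Convergence of the variance

For complete blocks, let $R(j,y)=\operatorname{Cov}(Y_i(0),Y_{i+j}(y))$, which does not depend on $i$. It vanishes if $|j|\ge4$ or $|y|>8\tau$. By Lemma 5, it is negligible unless $|y+j\tau b_k|\le8D$. Hence
$$\sum_{j,y}|R(j,y)|\lesssim\tau^{d/2-2\gamma}=\tau^{1+2\eta}.$$
Define $\sigma_k=\tau^{-1}\sum_{j,y}R(j,y)$. This number does not depend on $N,T$ or $g$.

Let $t_i=(L-i-3)/Q$ and $\Phi(y)=\int g(x)g(x+y)\,dx$. Let $\xi,\xi'$ be independent, with laws $P^{L-i-3}(0,\cdot)$ and $P^{L-i-j-3}(0,\cdot)$. A Riemann sum gives
$$N^{d/2}\sum_x\psi_i(x)\psi_{i+j}(x+y)=\mathbb E\,\Phi\Big(\frac{y+\xi-\xi'}{\sqrt N}\Big)+O(N^{-1/2}).$$
For $|j|\le3$ and $|y+j\tau b_k|\le8D$, the argument of $\Phi$ has mean $O(D/\sqrt N)$. By (8), its covariance is $2t_i\Sigma+O(Q^{-1/2})$. Replacing the individual steps by Gaussians costs $O(TN^{-3/2})$, by Taylor's formula. The right side therefore equals
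$$\|\mathcal P_{t_i}g\|_{L^2}^2+O(\tau^{c\eta}Q^{-1/2}).$$

Sum against $R(j,y)$ and over $i$, using $N^{2\gamma_*-d/2}=N^{-1}$. The boundedly many boundary indices contribute $O(\tau^{c\eta}/Q)$. Together with (24), this gives
$$\operatorname{Var}F_{N,T}=\sigma_kI_{T/N}(g)+O(\tau^{c\eta}Q^{-1/4})=\sigma_kI_{T/N}(g)+O(\tau_k^{-\omega/5}). \tag{25}$$

For $N=\lceil\tau_{k+1}^{1+\omega}\rceil$, both $k$ and $k+1$ are admissible. Applying (25) at both levels, with $T=N$ and a fixed $g\ne0$, gives $|\sigma_{k+1}-\sigma_k|\le C\tau_k^{-\omega/5}$. Thus $\sigma_k$ converges to some $\nu^2\ge0$.

### The Gaussian limit

We use the following Berry–Esseen bound [8]. For a centred $3$-dependent sequence whose sum has variance $s^2$, the Kolmogorov distance of the normalized sum from $\mathcal N(0,1)$ is at most $Cs^{-3}\sum\mathbb E|V_i|^3$.

With $T=N$, (24) and (25) now give the first limit in (d). If the limiting variance is zero, this convergence is immediate.

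For $H_0$, take $T=\lfloor NQ^{1/4}\rfloor$. By (21), replacing $H_0$ by $h^{-T}_0-vT$ costs at most
$$CN^{\gamma_*}T^{-\gamma_*+c\eta}\le\tau^{c\eta}Q^{-\gamma_*/4}\to0$$
in $L^2$. Since $I_{T/N}(g)\to I_\infty(g)<\infty$, the second limit follows.

### Positivity of $\nu$

Take $g\ge0$ with integral one. Put $F=\sum_xg_N(x)h^0_N(x)$ and $q_r=\mathbb E[g_NG^0_{N,r}]$ for $1\le r\le N$. We claim that
$$\operatorname{Cov}(F,z_{r,y})\ge\tfrac\beta4\operatorname{Var}(z)\,q_r(y).$$
For Gaussian noise, this follows by integration by parts. For bounded noise, replace $z=z_{r,y}$ by an independent copy $z'$, obtaining $F'$. If $2\lambda\beta\le1$, then (3) gives
$$(z'-z)(F'-F)\ge\tfrac\beta2(z'-z)^2\,(g_NG^0_{N,r})(y).$$
Taking expectations proves the claim, because $\mathbb E[(z'-z)^2\mid z]\ge\operatorname{Var}(z)$.

By Lemma 6 and translation invariance, each $q_r$ gives mass at least $1/2$ to a cube of side $C\sqrt N$. Hence $|q_r|_2^2\ge C^{-1}N^{-d/2}$. Bessel's inequality yields
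$$\operatorname{Var}F\ge\sum_{r,y}\frac{\operatorname{Cov}(F,z_{r,y})^2}{\operatorname{Var}(z)}\ge C^{-1}\beta^2\operatorname{Var}(z)\,N^{1-d/2}.$$
By (25), $\nu>0$. This completes the proof of the theorem. ∎
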